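\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\kk}{\mathfrak k}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title{Divisible domains in Grassmannians and other Nagano spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an irreducible Nagano space of rank at least two. We prove that every bounded convex divisible domain of $X$ is a translate of the standard symmetric domain. This settles the rigidity conjecture of van Limbeek and Zimmer for these spaces. When $X$ is of real type, convexity is not needed. In particular, for $2\le p\le n-2$, a proper divisible domain of $\Gr_p(\R^n)$ is the set of positive $p$-planes of a quadratic form of signature $(p,n-p)$.
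\end{abstract}

\section{Introduction}

\subsection{Divisible domains}\label{s:main}

Let $\g$ be a real simple Lie algebra with a nontrivial grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, let $G$ be its connected adjoint group and let $P$ be the normalizer of $\g_{-1}\oplus\g_0$. The flag manifold $X=G/P$, with base point $o$, is called an irreducible \emph{Nagano space}. The map $x\mapsto\exp(x)o$ identifies $V:=\g_1$ with a dense open subset of $X$. The translates of this subset are the \emph{affine charts}.

We say that $X$ has \emph{rank at least two} if it is neither a sphere nor a projective space over $\R$, $\mathbb C$, $\mathbb H$ or $\mathbb O$. We say that $X$ is \emph{of real type} if the highest restricted root of $\g$ has multiplicity one.

A domain $\Omega\subset X$, that is, a nonempty connected open set, is \emph{proper} if it is bounded in some affine chart, and \emph{properly convex} if it is bounded and convex in some affine chart. It is \emph{divisible} if a discrete subgroup of $\Aut(\Omega):=\{g\in G\mid g\Omega=\Omega\}$ acts cocompactly on it.

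There is always one example. If $\tau$ is a Cartan involution exchanging $\g_1$ and $\g_{-1}$, then
\[\mathbb D:=\{\exp(x-\tau x)\,o\mid x\in V\}\]
is a properly convex domain and a Riemannian symmetric space (see \cite{Na}). It is divisible by Borel's theorem \cite{Bo}.

\begin{theorem}
Let $X$ be an irreducible Nagano space of rank at least two and let $\Omega\subset X$ be a proper divisible domain. Suppose that $X$ is of real type, or that $\Omega$ is properly convex. Then $\Omega=g\mathbb D$ for some $g\in G$.
\end{theorem}

\begin{example}
The theorem applies with no convexity assumption to:
\begin{itemize}
\item the Grassmannians $\Gr_p(\R^n)$, $2\le p\le n-2$;
\item the Einstein universes of signature $(p,q)$, $p,q\ge1$, $p+q\ge3$;
\item the Shilov boundaries of irreducible tube domains of rank at least two, such as the Lagrangian Grassmannians;
\item the spaces of maximal isotropic subspaces of $\R^{n,n}$, $n\ge4$, and the Nagano spaces of the split groups $E_6$ and $E_7$.
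\end{itemize}
\end{example}

\begin{example}
It applies to properly convex domains in all the other spaces of rank at least two: the compact Hermitian symmetric spaces, the Grassmannians $\Gr_p(\mathbb H^n)$ and the groups $\mathrm{Sp}(n)$.
\end{example}

\begin{corollary}
Let $2\le p\le n-2$. A discrete subgroup of $\mathrm{PGL}(n,\R)$ acting cocompactly on a proper domain of $\Gr_p(\R^n)$ is, up to conjugacy and finite index, a cocompact lattice of $\mathrm{PO}(p,n-p)$, and the domain is the set of positive $p$-planes.
\end{corollary}

\subsection{The rigidity conjecture}

Real projective space contains many divisible convex domains which are not homogeneous (see \cite{Be2}). Van Limbeek and Zimmer \cite{LZ} conjectured that other flag manifolds do not: their convex divisible domains should be symmetric. See \cite[Conjecture~1.5]{Ga2} for a recent discussion.

They proved this for properly convex domains of $\Gr_p(\R^{2p})$. Zimmer \cite{Zi} showed that a flag manifold of a simple group can contain a proper divisible domain only if the parabolic subgroup is maximal. Galiay \cite{Ga1} treated the Shilov boundaries, and Chalumeau and Galiay \cite{CG} the Einstein universes. These two papers need no convexity, and a weaker hypothesis than divisibility. When $G$ is complex, methods of complex geometry are available (\cite{Fr}, \cite{KO}). To our knowledge the question was open for $\Gr_p(\R^n)$ with $n\neq2p$, even for convex domains, and for all $n\geq5$ without convexity.

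Our proof treats all these spaces at once. It has four steps. Let $h$ be the coroot of the highest restricted root. The element $\delta_\eps:=\exp((\log\eps)h)$ acts on $V=V_2\oplus V_1\oplus V_0$ by the scalars $\eps^2,\eps,1$.

\subsection{The Cartan projection at a contact point \textnormal{\itshape(see Section~\ref{c:cartan})}}

Call $p\in\partial\Omega$ a \emph{contact point} if it lies on the boundary of a Euclidean ball contained in $\Omega$. Every domain has such points.

\begin{proposition}
The elements of $\Aut(\Omega)$ which carry a fixed compact subset of $\Omega$ towards a contact point, along the normal, have their Cartan projections at bounded distance from the ray $\R_+h$.
\end{proposition}

The method resembles the one Benoist introduced in \cite[\S\S2.4 and 5]{Be1} to study proper actions. One works modulo compact subsets of $G$ and reads the Cartan projection from norms in a representation, so that a geometric condition becomes a system of linear inequalities in a Cartan subspace. Here the ball provides the inequalities. In rank at least two, their solutions are determined up to a bounded error. This is the step that fails in real projective space.

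\subsection{Blowing up \textnormal{\itshape(see Section~\ref{c:blow})}}

The contact points fill a set of positive measure in a $C^{1,1}$ hypersurface. We dilate $\Omega$ by $\delta_\eps^{-1}$ at a typical one.

\begin{proposition}
Some translate of $\Omega$ has a relatively compact orbit in $G/\Aut(\Omega)$ under a solvable group $R$ which acts simply transitively on the region above a paraboloid of $V_2\oplus V_1$.
\end{proposition}

Rescaling arguments of this kind go back to Benz\'ecri \cite{Bz} and Frankel \cite{Fr}, and are used in \cite{LZ}. That a blow-up at a typical point may be recentred is a principle of Preiss \cite{Pr}.

\subsection{Invariance \textnormal{\itshape(see Section~\ref{c:inv})}}

Using minimal sets and supporting hypersurfaces, we then find a fixed point.

\begin{proposition}
Some translate of $\Omega$ is invariant under $R$.
\end{proposition}

\subsection{Symmetry \textnormal{\itshape(see Section~\ref{c:sym})}}

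The group $\Aut(\Omega)$ is unimodular and $R$ is not. This forces $\Aut(\Omega)$ to be transitive, and then $\Omega$ to be symmetric. Unimodularity plays a similar role in Hano's theorem on bounded homogeneous complex domains \cite{Ha}.

\subsection{Scope}

The hypothesis ``real type or convex'' is used only in \ref{s:contact}. We do not treat nonconvex domains in the spaces of Example~2, nor the spaces of rank one, nor flag manifolds which are not Nagano spaces.

\section{Preliminaries}

\subsection{Two gradings}\label{s:grad}

Let $\zeta\in\g_0$ be the element defining the grading and $\kappa$ the Killing form. We use the scalar product $\langle x,y\rangle=-\kappa(x,\tau y)$. Let $K=G^\tau$, let $L$ be the centralizer of $\zeta$ and $K_L=K\cap L$. Then $P=L\exp(\g_{-1})$. On the chart $V$, the group $L$ acts linearly, and $\exp(\g_{-1})$ fixes $o=0$ with identity derivative.

Fix a Cartan subspace $\mathfrak a\ni\zeta$ on which $\tau=-1$, and a system of positive restricted roots containing the set $\Phi$ of roots of $V$. Let $\theta$ be the highest root, $h\in\mathfrak a$ its coroot and $m=\dim\g_\theta$. The subgroup $G_\theta$ generated by $\exp\g_{\pm\theta}$ is locally isomorphic to $\mathrm{SO}(m+1,1)$. Let $\sigma\in K\cap G_\theta$ represent the reflection in $\theta$.

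Write $\g^j$ for the $j$-eigenspace of $\ad h$, and put $\g_i^j=\g_i\cap\g^j$ and $V_j=\g_1^j$. Then
\[\g^2=V_2=\g_\theta,\qquad \g^1=V_1\oplus\g_0^1,\qquad V=V_2\oplus V_1\oplus V_0,\qquad \sigma\g_i^j=\g_{i-j}^{-j}.\]
We write $x=x_2+x_1+x_0$ and $\Phi=\{\theta\}\cup\Phi_1\cup\Phi_0$ accordingly. Since $\theta$ is long, $G_\theta$ centralizes $V_0$ and $\g_{-1}^0$. The centralizer $L^0$ of $h$ in $L$ acts on $V_2$ by similarities.

The group $N:=\exp(\g^1\oplus\g^2)$ acts affinely on $V$. It is generated by the translations by $V_2\oplus V_1$ and by the maps
\[\exp(Y)x=\big(x_2+[Y,x_1]+\tfrac12[Y,[Y,x_0]]\big)+\big(x_1+[Y,x_0]\big)+x_0\qquad(Y\in\g_0^1).\]

\begin{lemma}
a) For nonzero $e\in V_2$, the maps $\g_0^{-1}\to V_1$, $Y\mapsto[Y,e]$, and $\g_0^1\to V_1^*$, $Y\mapsto\langle[Y,\cdot],e\rangle$, are bijective.

b) $[\g_0^{-1},V_1]=V_0$. Equivalently, no nonzero element of $V_0$ commutes with $\g_0^1$.
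\end{lemma}

\begin{proof}
a) By the theory of $\mathfrak{sl}_2$, the map $\ad e:\g^{-1}\to\g^1$ is bijective. This gives the first assertion, and the second follows by taking adjoints.

b) The two statements are adjoint to each other. An element of $V_0$ commuting with $\g_0^1$ centralizes $\g^1\oplus\g^2$. In a simple Lie algebra, the nilradical of a proper parabolic subalgebra contains its centralizer.
\end{proof}

\subsection{A system of linear inequalities}\label{s:roots}

From now on $X$ has rank at least two. The restricted root system is reduced, and $\zeta$ is dual to a simple root whose coefficient in $\theta$ is $1$. The rank assumption excludes exactly the end nodes of the diagrams of type $A$.

\begin{lemma}
Let $H\in\mathfrak a$ satisfy $\theta(H)=0$, $\beta(H)=0$ for all long $\beta\in\Phi_0$, and $\gamma(H)\ge0$ for all long $\gamma\in\Phi_1$. Then $H=0$. Consequently, if these conditions hold up to a bounded error, then $H$ is bounded.
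\end{lemma}

\begin{proof}
For each long $\gamma\in\Phi_1$ there is a long $\beta\in\Phi_0$ with $\langle\gamma,\beta^\vee\rangle=1$. We check this by type.
\begin{itemize}
\item $A_{n-1}$: $\Phi=\{e_i-e_j\mid i\le p<j\}$ with $2\le p\le n-2$. For $\gamma=e_1-e_j$ take $\beta=e_2-e_j$, and for $\gamma=e_i-e_n$ take $\beta=e_i-e_{n-1}$.
\item $B_n$ or $D_n$, first node: $\gamma=e_1\pm e_j$ with $j\ge3$. Take $\beta=e_1-e_2$.
\item $C_n$: there is no long root in $\Phi_1$.
\item $D_n$, last node, $n\geq4$: $\gamma=e_i+e_j$ with $i\le2<j$. Take $\beta=e_j+e_k$ with $k>2$, $k\ne j$.
\item $E_6$ and $E_7$: there are respectively $3$ and $5$ such roots $\beta$ for each $\gamma$.
\end{itemize}
Then $\gamma'=\theta+\beta-\gamma=-s_\theta s_\beta\gamma$ is a long root of $\Phi_1$ and $\gamma(H)+\gamma'(H)=0$. Hence all long roots of $\Phi$ vanish on $H$. These roots span $\mathfrak a^*$. The last assertion follows by homogeneity.
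\end{proof}

\subsection{Lines and walls}\label{s:walls}

A \emph{line} is a translate of the sphere $S:=G_\theta o=V_2\cup\{\sigma o\}$. A \emph{wall} is a translate of $Z_\infty:=X\setminus V$. The walls form the compact flag manifold $G/L\exp(V)$. Those which do not contain $o$ form its dense open cell $\exp(\g_{-1})Z_\infty$.

Put $Z_0:=\sigma Z_\infty=\sigma^{-1}Z_\infty$. This wall contains $o$. It is preserved by $L^0$ and by $\exp\g_i^j$ for $i\ge j$.

\begin{lemma}
a) $Z_0\cap V=V_1\oplus V_0$.

b) A line which is not contained in a wall $Z$ meets it in exactly one point $p$, and the pair $(p,Z)$ is a translate of $(o,Z_0)$. In particular every line meets every wall.
\end{lemma}

\begin{proof}
a) The translations by $V_1\oplus V_0$ preserve $Z_0$, which gives one inclusion. If $x_2\ne0$, then by Lemma~\ref{s:grad} we can move $x$ to $x_2$ using $\exp\g_0^{-1}$ and $\exp V_0$. These groups preserve $Z_0$, and $x_2\notin Z_0$ because $\sigma x_2\in V_2$.

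b) We may assume that $Z=Z_\infty$ and that the line contains $o$. It is then a translate of $S$ under $P=K_LL^0\exp(\g_0^1)\exp(\g_{-1})$. The groups $L^0$ and $\exp\g_0^1$ preserve $S$. So does $\exp\g_{-1}$: the vector field of $w\in\g_{-1}$ at $x\in V_2$ is a multiple of $[x,[x,w]]\in V_2$. Thus the line is $kS$ with $k\in K_L$, and $p=k\sigma o$.
\end{proof}

The walls which do not contain $\sigma o$ are parametrized by the abelian algebra $\sigma\g_{-1}$:
\[Z(c,Y,w):=\exp(c+Y+w)Z_0,\qquad(c,Y,w)\in V_2\times\g_0^1\times\g_{-1}^0.\]
We have $\delta_\eps Z(c,Y,w)=Z(\eps^2c,\eps Y,w)$. The group $N$ fixes $\sigma o$, so it permutes these walls. It does not change $w$, since $\delta_\eps u\delta_\eps^{-1}\to1$ as $\eps\to0$ for $u\in N$.

For $w\in\g_{-1}^0$ put $q_w(x_1)=\frac12[[w,x_1],x_1]$. Then
$\exp(w)(x_2+x_1)=\exp(x_2+x_1+[w,x_1])o=x_2+q_w(x_1)+x_1$. Therefore
\begin{equation}\label{e:trace}
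Z(c,Y,w)\cap(V_2\oplus V_1)=\{x_2=c+[Y,x_1]+q_w(x_1)\}.
\end{equation}

\subsection{Translates of $\Omega$}\label{s:trans}

For the rest of the paper, $\Omega$ is a divisible domain. We assume until Section~\ref{c:sym} that it is bounded in $V$. The closed subgroup $\Aut(\Omega)$ acts properly on $\Omega$, as it does for any proper domain \cite{Zi}. It contains a cocompact lattice, so it is unimodular.

We give the set $\mathcal T$ of translates $g\Omega$ the topology of $G/\Aut(\Omega)$. The condition $x\in\Omega'$ is open in $(x,\Omega')$. The condition $Z\cap\Omega'=\emptyset$ is closed in $(Z,\Omega')$.

A family of translates is \emph{bounded} if it is relatively compact in $\mathcal T$. It is \emph{bounded at $x$} if it is relatively compact in $\{\Omega'\in\mathcal T\mid x\in\Omega'\}$. In that case its members contain a common neighbourhood of $x$.

By a \emph{disc} we mean a ball centred at $0$ in a subspace $kV_2$, with $k\in K_L$. The root spaces of the long roots of $\Phi$ are such subspaces.

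\begin{lemma}
The discs contained in the members of a bounded family have bounded radius.
\end{lemma}

\begin{proof}
Otherwise, passing to the limit, $\overline\Omega$ contains a line. This line does not meet $Z_\infty$, contrary to Lemma~\ref{s:walls}.
\end{proof}

\section{The Cartan projection at a contact point}\label{c:cartan}

In this section we prove Proposition~\ref{s:cartan}, the precise form of the first step. Norms of elements of $L$ are operator norms on $V$. By the Cartan decomposition of $L$, every $\ell\in L$ restricts to a similarity of ratio $\|\ell\|$ from some $kV_2$ onto some $k'V_2$.

\subsection{Frames}\label{s:frames}

\begin{lemma}
One can choose $\ell_y\in L$, for $y\in\Omega$, so that $\|\ell_y\|$ is bounded and the family $\ell_y^{-1}(\Omega-y)$ is bounded at $o$.
\end{lemma}

\begin{proof}
Write $y=gx$ with $g\in\Aut(\Omega)$ and $x$ in a fixed compact subset of $\Omega$. The element $\exp(-y)g\exp(x)$ fixes $o$, so it equals $\ell_y\exp(w)$ with $\ell_y\in L$ and $w\in\g_{-1}$. Thus
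\[\exp(w)(\Omega-x)=\ell_y^{-1}(\Omega-y)\subset V.\]
The wall $\exp(-w)Z_\infty$ therefore misses a fixed ball around $o$. Such walls form a compact subset of the cell $\exp(\g_{-1})Z_\infty$, so $w$ is bounded. Hence the family is bounded at $o$. Its members contain a common ball $B$ around $o$, and the inclusion $y+\ell_yB\subset\Omega$ bounds $\|\ell_y\|$.
\end{proof}

\subsection{Supporting walls}\label{s:support}

Let $\mathcal Z(\Omega)$ be the interior of the set of walls disjoint from $\Omega$. It contains $Z_\infty$. The next lemma is a form of Zimmer's dual convexity theorem \cite{Zi}.

\begin{lemma}
Every $p\in\partial\Omega$ lies on a wall belonging to the closure of $\mathcal Z(\Omega)$.
\end{lemma}

\begin{proof}
Let $y_j\in\Omega$ tend to $p$ and put $\ell_j=\ell_{y_j}$. As $p\notin y_j+\ell_jB$, we have $\|\ell_j^{-1}\|\to\infty$. Choose $k_j\in K_L$ such that $\ell_j$ has ratio $\|\ell_j^{-1}\|^{-1}$ on $k_jV_2$. After extraction, $k_j\to k$ and $\ell_j^{-1}(\Omega-y_j)=g_j\Omega$ with $g_j\to g$.

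Choose $Z\in\mathcal Z(\Omega)$ with $k\sigma o\notin gZ$. For large $j$, the wall $g_jZ$ meets the line $k_jS$ at a point $z_j\in k_jV_2$ which stays bounded. The wall $\exp(y_j)\ell_jg_jZ$ belongs to $\mathcal Z(\Omega)$ and contains $y_j+\ell_jz_j$, which tends to $p$.
\end{proof}

\subsection{The main estimate}\label{s:cartan}

A \emph{contact pair} $(p,\nu)$ consists of a point $p\in\partial\Omega$ and a unit vector $\nu$ such that $\Omega$ contains the open ball $B(p+r\nu,r)$ for some $r>0$.

\begin{proposition}
Let $(p,\nu)$ be a contact pair.

a) Some wall disjoint from $\Omega$ contains $p$ and is, near $p$, a submanifold of codimension $m$.

b) We can write $\nu=ke$, with $k\in K_L$ and $e\in V_2$, so that the family $\delta_\eps^{-1}k^{-1}(\Omega-p)$, for small $\eps>0$, is bounded at $e$.
\end{proposition}

\begin{proof}
Take $p=0$, and let $Z\ni0$ be a wall disjoint from $\Omega$. The subspaces $kV_2$ span $V$, by Lemma~\ref{s:grad}. So some line through $0$ enters the ball and is not contained in $Z$. By Lemma~\ref{s:walls}, $Z\in PZ_0$, which proves a).

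Since $L=K_LL^0\exp(\g_0^{-1})$, the description of the stabilizer of $Z_0$ gives $Z=k\exp(w)Z_0$ with $k\in K_L$ and $w\in\g_{-1}^0$. We may assume $k=1$. The tangent space $V_1\oplus V_0$ of $Z$ is orthogonal to $\nu$, so $e:=\nu\in V_2$.

The translate $\Omega'=\exp(-w)\Omega$ misses $Z_0$ and contains a ball $B(re,r)$, for a smaller $r$. Put $y=\eps^2e$ and $\ell=\ell_y$. As $w$ commutes with $y$,
\[\ell^{-1}\exp(-y)\Omega'=\exp(-\Ad(\ell^{-1})w)\,\ell^{-1}(\Omega-y).\]
The $L$-module $\g_{-1}$ is dual to $V$, so $|\Ad(\ell^{-1})w|\le\|\ell\|\,|w|$. Hence
\begin{equation}\label{e:frame}
\text{the family }\ \ell^{-1}\exp(-y)\Omega'\ \text{ is bounded at }o.
\end{equation}
We claim that $\delta_\eps^{-1}\ell$ is bounded in $L$. To prove it, we are free to multiply $\ell$ on the right by bounded elements of $L$. Implied constants below do not depend on $\eps$.

\emph{Reduction to $L^0$.} Since $\Omega'$ contains $B(y,\eps^2)$, the domain in \eqref{e:frame} contains a disc of radius $\eps^2\|\ell^{-1}\|$. By Lemma~\ref{s:trans},
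\begin{equation}\label{e:inv}
\|\ell^{-1}\|\lesssim\eps^{-2}.
\end{equation}
Modulo $K_L$ on the right, write $\ell=\ell_0\exp(Y)$ with $\ell_0\in L^0$ and $Y\in\g_0^{-1}$. Let $\lambda$ be the ratio of $\ell_0$ on $V_2$. For a fixed ball $B$ around $0$, the set $y+\ell B$ lies in $\Omega'$, so it misses $\{x_2=0\}$. This gives $\lambda\lesssim\eps^2$.

On the other hand $\ell^{-1}(\ell_0e)=\exp(-Y)e$, so \eqref{e:inv} gives $|\exp(-Y)e|\lesssim\lambda\eps^{-2}\lesssim1$. The $V_2$-component of this vector is $e$, so $\lambda\asymp\eps^2$. Its $V_1$-component is $-[Y,e]$, so $Y$ is bounded by Lemma~\ref{s:grad}. Using the Cartan decomposition of $L^0$, we may now assume that
\[\ell=k_0\exp(H),\qquad k_0\in K\cap L^0,\quad H\in\mathfrak a,\quad e^{\theta(H)}\asymp\eps^2.\]

\emph{Long roots $\gamma\in\Phi_1$.} The ball $B(re,r)$ contains the translate by $y$ of a disc of radius $\asymp\eps$ in $k_0\g_\gamma$. By \eqref{e:frame} and Lemma~\ref{s:trans}, $e^{\gamma(H)}\gtrsim\eps$.

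\emph{Long roots $\beta\in\Phi_0$.} We have $e^{\beta(H)}\le\|\ell\|\lesssim1$. The ball $B(re,r)$ contains the translate by $re$ of the disc of radius $r$ in $k_0\g_\beta$. So the domain in \eqref{e:frame} contains $z+\Delta$, where $z\in V_2$ and $\Delta$ is the disc of radius $re^{-\beta(H)}$ in $\g_\beta$. Some element of the compact group $K\cap G_\theta$ sends $z$ to $o$. It centralizes $\g_\beta$, so it sends $z+\Delta$ to $\Delta$. Lemma~\ref{s:trans} now gives $e^{\beta(H)}\gtrsim1$.

By Lemma~\ref{s:roots}, $H-(\log\eps)h$ is bounded, and the claim follows. Finally,
\[\delta_\eps^{-1}\Omega=\exp(e)\,(\delta_\eps^{-1}\ell_y)\,\ell_y^{-1}(\Omega-y)\]
is bounded at $e$.
\end{proof}

\section{Blowing up}\label{c:blow}

Let $e\in V_2$ be a unit vector and $Q$ a quadratic form on $V_1$. Let $U\subset N$ be the stabilizer of the function $\langle x_2,e\rangle-Q(x_1)$ on $V_2\oplus V_1$. Its elements are
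\begin{equation}\label{e:U}
u(\xi,\eta)=\exp\big(Q(\xi)e+\eta+\xi\big)\exp(Y_\xi),\qquad\xi\in V_1,\quad\eta\in V_2\cap e^\perp,
\end{equation}
where $Y_\xi\in\g_0^1$ is defined by $\langle[Y_\xi,\cdot],e\rangle=2Q(\xi,\cdot)$. The group $U$ is normalized by the $\delta_\eps$. Put $R=U\cdot\{\delta_\eps\mid\eps>0\}$. The orbit $Re$ is
\[D:=\{x_2+x_1\mid\langle x_2,e\rangle>Q(x_1)\}.\]
We show in this section that, for suitable $e$ and $Q$, the group $R$ has a bounded orbit in $\mathcal T$.

\subsection{The size of the contact set}\label{s:contact}

\begin{lemma}
There are a unit vector $e\in V_2$, a number $\eps_0>0$, a $C^{1,1}$ hypersurface $M\subset V$ with unit normal $\nu$, and a compact set $A\subset M$ of positive area, such that $\nu(A)\subset K_Le$ and the family
\[\delta_\eps^{-1}k^{-1}(\Omega-p)\qquad(p\in A,\ k\in K_L,\ ke=\nu(p),\ 0<\eps\le\eps_0)\]
is bounded at $e$.
\end{lemma}

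\begin{proof}
Through each contact point passes a piece of smooth hypersurface disjoint from $\Omega$. If $m=1$, this is Proposition~\ref{s:cartan}.a. If $\Omega$ is properly convex, we take the chart $V$ in which it is convex and use a supporting hyperplane. So for each contact pair $(p,\nu)$ there is a rational $r>0$ such that $B(p+r\nu,r)\subset\Omega$, and such that inside $B(p,5r)$ this hypersurface separates $B(p+r\nu,r)$ from $B(p-r\nu,r)$.

The group $K\cap L^0$ has at most two orbits on the unit sphere of $V_2$, so two vectors $e$ suffice in Proposition~\ref{s:cartan}.b. The choice of $k$ there is immaterial, because the stabilizer of $e$ in $K_L$ fixes $h\in\R[e,\tau e]$.

We can thus divide the contact pairs into countably many classes with the following properties. In each class, $r$ and $e$ are constant, Proposition~\ref{s:cartan}.b holds with one $\eps_0$ and one compact family, and both $p$ and $p+r\nu$ vary by less than $r$.

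Let $(p,\nu)$ and $(p',\nu')$ be in one class. The ball $B(p'+r\nu',r)$ lies in $\Omega\cap B(p,5r)$ and meets $B(p+r\nu,r)$. Hence it misses $B(p-r\nu,r)$. By symmetry, we get $|r(\nu+\nu')\pm(p'-p)|\ge2r$ for both signs. Moreover $p'$ lies in neither of the balls $B(p\pm r\nu,r)$. These two facts give
\[|\nu'-\nu|\le|p'-p|/r,\qquad|\langle p'-p,\nu\rangle|\le|p'-p|^2/2r.\]
These are the hypotheses of Whitney's extension theorem in class $C^{1,1}$ \cite[Ch.~VI]{St1}. It provides a $C^{1,1}$ function which vanishes, with gradient $\nu$, at the points $p$ of the class. The closure $A$ of this set of points therefore lies in a $C^{1,1}$ hypersurface with normal $\nu$. The required boundedness passes to the closure.

Every point of $\Omega$ is of the form $p+t\nu$ for a contact pair: take $p$ to be a nearest boundary point. The maps $(p,t)\mapsto p+t\nu(p)$ are locally Lipschitz on the sets $A\times\R$. So one of the sets $A$ has positive area.
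\end{proof}

\subsection{A bounded orbit}\label{s:orbit}

\begin{proposition}
There are a quadratic form $Q$ and a translate $\Omega_\infty\subset V$ of $\Omega$ whose $R$-orbit is bounded at $e$.
\end{proposition}

\begin{proof}
For $p\in A$ with $\nu(p)=ke$, let $\pi_p$ be the orthogonal projection onto $k(V_2\cap e^\perp)$. This subspace is tangent to $M$ at $p$, and is zero in real type. The map $p\mapsto\pi_p$ is Lipschitz. After shrinking $M$ and $A$, extend it to a Lipschitz map from $M$ to the projections onto $(m-1)$-dimensional subspaces almost tangent to $M$. Put
\[d(p,q)=|p-q|+|\pi_p(q-p)|^{1/2}.\]
Since $\pi$ is Lipschitz, $d$ is symmetric and satisfies the triangle inequality, up to multiplicative constants. Its balls of small radius $\eps$ have area $\asymp\eps^{\dim V+m-2}$. Lebesgue's density theorem holds for such a doubling family of balls \cite[Ch.~I]{St2}.

Choose a $d$-density point of $A$ at which the Lipschitz map $\nu$ is differentiable. We may assume that this point is $0$ and that $\nu(0)=e$. Near $0$, the hypersurface $M$ is the graph $\langle x,e\rangle=f(x')$ of a function on $e^\perp$. For some quadratic form $\widetilde Q$,
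\[f=\widetilde Q+o(|x'|^2),\qquad\nabla f=\nabla\widetilde Q+o(|x'|).\]
Let $Q$ be the restriction of $\widetilde Q$ to $V_1$.

Fix $\xi\in V_1$ and $\eta\in V_2\cap e^\perp$. The point of $M$ above $\eps^2\eta+\eps\xi$ is at $d$-distance $O(\eps)$ from $0$. By density, it is at $d$-distance $o(\eps)$ from some $p_\eps\in A$. This implies
\[\delta_\eps^{-1}p_\eps\longrightarrow Q(\xi)e+\eta+\xi.\]

Write $\nu(p_\eps)=k_\eps e$ with $k_\eps=\exp(Y_\eps+\tau Y_\eps+T_\eps)\in K_L$, where $Y_\eps\in\g_0^1$ and $T_\eps\in\g_0^0$ are $O(\eps)$. The $V_1$-component of $\nu(p_\eps)$ equals $[\tau Y_\eps,e]+O(\eps^2)$, and it also equals $-\eps\nabla Q(\xi)+o(\eps)$. The adjoint of $\ad Y$ is $-\ad\tau Y$, so Lemma~\ref{s:grad} gives $\eps^{-1}Y_\eps\to Y_\xi$. Hence
\[\delta_\eps^{-1}k_\eps\delta_\eps=\exp(\eps^{-1}Y_\eps+\eps\tau Y_\eps+T_\eps)\longrightarrow\exp(Y_\xi).\]
With the notation \eqref{e:U}, we have shown that $u_\eps:=\delta_\eps^{-1}\exp(p_\eps)k_\eps\delta_\eps$ tends to $u(\xi,\eta)$.

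Let $\Omega_\infty$ be a limit point of $\delta_\eps^{-1}\Omega$ as $\eps\to0$. It misses $Z_\infty$. For fixed $t>0$ and small $\eps$, the domain
\[\delta_t^{-1}u_\eps^{-1}\,\delta_\eps^{-1}\Omega=\delta_{t\eps}^{-1}k_\eps^{-1}(\Omega-p_\eps)\]
belongs to the family of Lemma~\ref{s:contact}. So $\delta_t^{-1}u(\xi,\eta)^{-1}\Omega_\infty$ belongs to the closure of that family, for all $t,\xi,\eta$.
\end{proof}

\section{Invariance}\label{c:inv}

We now pass from a bounded orbit of $R$ to a fixed point.

\subsection{Orbits of subgroups of $N$}\label{s:fibres}

\begin{lemma}
Let $\uu=\uu^1\oplus\uu^2$ be a graded subalgebra of $\g^1\oplus\g^2$, with $\uu^2$ a hyperplane of $V_2$. Let $W\subset V$ be an open set which is invariant under $\exp\uu$ and contains no coset of $V_2$. Then, for every $x\in W$, the map
\[\uu^1\to V_1,\qquad v+Y\mapsto v+[Y,x_0]\qquad(v\in V_1,\ Y\in\g_0^1)\]
is injective.
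\end{lemma}

\begin{proof}
Suppose that $v+Y\ne0$ is in the kernel. Then $Y\neq0$, and $\exp(t(v+Y))x=x+t[Y,x_1]$. By Lemma~\ref{s:grad} we may perturb $x_1$ so that $[Y,x_1]\notin\uu^2$. Then $W$ contains $x+V_2$, a contradiction.
\end{proof}

\subsection{A fixed point}\label{s:fixed}

\begin{proposition}
There is an $R$-invariant translate $\Omega_1$ of $\Omega$ with $e\in\Omega_1\subset V$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be a minimal compact $R$-invariant subset of the closure of $R\,\Omega_\infty$ in $\mathcal T$. All members of $\mathcal F$ lie in $V$ and contain $e$, hence $D$. Choose $\Omega_1$ in a $U$-minimal subset of $\mathcal F$, and let $\Omega_2$ be a limit point of $\delta_\eps\Omega_1$ as $\eps\to0$. Put
\[W=\bigcup_{g\in R}g\Omega_2.\]
This is an $R$-invariant domain in $V$. By minimality it contains every member of $\mathcal F$. We shall prove that $W=\Omega_1$.

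\emph{First step: if $Z=Z(c,Y,w)$ misses $\Omega_1$, then $Z(0,0,w)$ misses $W$.}
Let $O$ be a small open neighbourhood of $1$ in $G$. By $U$-minimality there is a finite set $C\subset U$ such that $U\Omega_1\subset CO\Omega_1$ in $\mathcal T$. Let $u\in U$. For each $\eps$ we then find $c_\eps\in C$ and $g_\eps\in O$ such that $\delta_\eps^{-1}u\delta_\eps c_\eps g_\eps$ preserves $\Omega_1$. Thus $u\delta_\eps c_\eps g_\eps Z$ misses $\delta_\eps\Omega_1$.

Any limit of $\delta_\eps c_\eps g_\eps Z$ is of the form $Z(0,0,w')$, and $w'$ is close to $w$ when $O$ is small. Letting first $\eps\to0$ and then $O$ shrink, we see that $uZ(0,0,w)$ misses $\Omega_2$. Since $Z(0,0,w)$ is invariant under the $\delta_\eps$, it misses $W$.

\emph{Second step: $W$ contains no coset $x+V_2$.}
By the first step, $Z(0,0,w)$ misses $W$ for all $w$ in a nonempty open set. If $x+V_2\subset W$, these walls can meet the line $\exp(x)S$ only at $\exp(x)\sigma o$. Containing this point is an algebraic condition on $w$, so it also holds for $w=0$. But $Z_0$ meets $x+V_2$ in exactly one point. This contradicts Lemma~\ref{s:walls}.b.

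\emph{Third step: $W+te\subset W$ for $t\ge0$.}
Apply Lemma~\ref{s:fibres} to the Lie algebra of $U$, for which $\dim\uu^1=\dim V_1$. It shows that each $x\in W$ is uniquely of the form $u(se+x_0)$, with $u\in U$ and $s\in\R$, and that $s$ is continuous in $x$.

If $s=0$, some $\Omega'\in\mathcal F$ contains $x_0$. The bounded family $\delta_\eps^{-1}\Omega'-x_0$ then contains arbitrarily large discs, contrary to Lemma~\ref{s:trans}. As $W$ is connected and contains $e$, we get $s>0$ on $W$. Therefore $x+te=u((s+t)e+x_0)$ lies in $Rx$.

\emph{Fourth step: every wall $Z=Z(c,Y,w)$ in $\mathcal Z(\Omega_1)$ misses $W$.}
Since $Z$ misses $D$, formula \eqref{e:trace} shows that the polynomial
\[\varphi(x_1)=Q(x_1)-\langle c+[Y,x_1]+q_w(x_1),e\rangle\]
is nonnegative. This remains true when $Y$ is perturbed, so its quadratic part is positive definite. Let $\xi$ be the point where $\varphi$ is minimal, and $t=\varphi(\xi)\ge0$.

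The polynomial attached to the wall $u(\xi,\eta)^{-1}Z$ is $\varphi(\cdot+\xi)$, which has no linear term. For a suitable $\eta$ we therefore have
\[u(\xi,\eta)^{-1}Z=Z(-te,0,w)=\exp(-te)Z(0,0,w).\]
This wall misses $W$ by the first and third steps. Hence so does $Z$.

The walls of the fourth step are dense in $\mathcal Z(\Omega_1)$. By Lemma~\ref{s:support}, $W$ does not meet the boundary of $\Omega_1$. As $W$ is connected, $W=\Omega_1$.
\end{proof}

\section{Symmetry}\label{c:sym}

This section completes the proof of Theorem~\ref{s:main}. We replace $\Omega$ by $\Omega_1$. The Lie algebra of $\Aut(\Omega)$ now contains $h$. For $j\ne0$, let $\h^j$ be its intersection with $\g^j$. Let $\h$ be the subalgebra generated by $h$ and the $\h^j$, and $H\subset\Aut(\Omega)$ the corresponding connected subgroup.

\subsection{Transitivity}\label{s:transitive}

\begin{proposition}
The spaces $\h^{\pm2}$ are hyperplanes of $\g^{\pm2}$. The projections $\h^1\to V_1$ and $\h^{-1}\to\g_0^{-1}$ are bijective. The group $H$ is transitive on $\Omega$.
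\end{proposition}

\begin{proof}
By Lemma~\ref{s:trans}, no translate of $\Omega$ contains a coset of $V_2$. Hence $\dim\h^2\le m-1$. The group generated by $\exp(\h^1\oplus\h^2)$ and the $\delta_\eps$ is closed and has no nontrivial compact subgroup, so it acts freely on $\Omega$. It preserves the cosets of $V_2\oplus V_1$. Hence $\dim\h^1+\dim\h^2\le\dim V_1+m-1$. Adding,
\[\dim\h^1+2\dim\h^2\le\dim V_1+2(m-1).\]
All three inequalities are equalities, because $U\subset\Aut(\Omega)$.

Applying the same argument to $\sigma\Omega\cap V$ gives the three inequalities for $\h^{-1}$ and $\h^{-2}$. Since $\Aut(\Omega)$ is unimodular, $\ad h$ has trace zero on its Lie algebra. So these are equalities too.

Lemma~\ref{s:fibres}, applied to $\Omega$ at $e$ and to $\sigma\Omega\cap V$ at $\sigma e\in V_2$, shows that the two projections are bijective.

The tangent space to $He$ at $e$ contains $V_2\oplus V_1$. Let $v+Y\in\h^1$ and $Y'+w'\in\h^{-1}$, where $v\in V_1$ and $Y'\in\g_0^{-1}$ are arbitrary. The vector field of their bracket takes at $e$ the value $[v,Y']$ modulo $V_2$. These vectors span $V_0$ by Lemma~\ref{s:grad}.b. So $He$ is open.

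By the third step of \ref{s:fixed}, every $H$-orbit in $\Omega$ contains a point $e+x_0$. The translation by $x_0$ commutes with $h$, so the same argument applies to $\Omega-x_0$. All orbits are therefore open, and $\Omega$ is connected.
\end{proof}

\subsection{The symmetry at $e$}\label{s:symmetry}

Let $\kk\subset\h$ be the stabilizer of $e$. It lies in the Lie algebra of a compact group.

\begin{lemma}
There is a unique $\zeta'\in\Ad(\exp e)(\zeta+\g_{-1})$ with $\kappa(\zeta',\h)=0$. The involution $s=\exp(i\pi\ad\zeta')$ of $\g$ preserves $\h$, sends $h$ to $-h$, and has $\kk$ as its fixed space in $\h$.
\end{lemma}

\begin{proof}
The form $\kappa(\Ad(\exp e)\zeta,\cdot)$ restricts to a real character of the stabilizer of $e$ in $\g$, so it vanishes on $\kk$. By transitivity, $\kappa$ identifies $\Ad(\exp e)\g_{-1}$ with the dual of $\h/\kk$. This proves that $\zeta'$ exists and is unique. Uniqueness gives $[\kk,\zeta']=0$. Since $\zeta+w=\Ad(\exp w)\zeta$, the pair $(e,\zeta')$ is a translate of $(o,\zeta)$. Thus $s$ is an involution, and its fixed space in $\h$ is $\kk$.

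Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple with $f\in\R\tau e$. Write $\zeta'=\Ad(\exp e)(\zeta+w_0+w_1+w_2)$ with $w_j\in\g_{-1}^{-j}$. Orthogonality to $\h^1$ gives $w_1=0$. Orthogonality to $\h^2=V_2\cap e^\perp$ gives $w_2=cf$ for a scalar $c$. So $\zeta'=\zeta-e+w_0+c(f+h-e)$. Orthogonality to $h$ gives $c=-\frac12$.

Now replace $\Omega$ by $\exp(-w_0)\Omega$. This affects neither $e$, $h$, $f$ nor the conclusions of Proposition~\ref{s:transitive}, and we obtain
\[\zeta'=\zeta_0-\tfrac12(e+f),\qquad\text{where }\zeta_0=\zeta-\tfrac12h.\]
The element $\zeta_0$ commutes with $e,h,f$, so $sh=-h$. It acts by $\frac12$ on $V_1$ and by $-\frac12$ on $\g_0^1$.

Consider the form $\omega(x,y)=\kappa([\zeta',x],y)$. It vanishes on $\h\times\h$ and satisfies $\omega(x,sy)=-\omega(x,y)$. On $\g^1\times\g^{-1}$ it equals $\kappa([\zeta_0,x],y)$, which is nondegenerate. The annihilator of $\h^1$ in $\g^{-1}$ therefore has dimension $\dim V_1$. It contains both $\h^{-1}$ and $s\h^1$, so $s\h^1=\h^{-1}$.

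Similarly, $s\h^2$ and $\h^{-2}$ both equal the hyperplane of $\g^{-2}$ which is $\kappa$-orthogonal to $\zeta'$. Thus $s$ preserves a generating subspace of $\h$.
\end{proof}

\subsection{Proof of the theorem}

Write $\h=\kk\oplus\mm$, where $s=-1$ on $\mm$. Let $\g'_{i}$ be the eigenspaces of $\ad\zeta'$. By transitivity, the projection of $\mm\subset\g'_1\oplus\g'_{-1}$ onto $\g'_1$ is bijective.

\emph{The algebra $\h$ is reductive.} Let $\mathfrak r$ be the kernel of the restriction of $\kappa$ to $\h$. It is an $s$-invariant ideal. It lies in $\mm$, because $\kappa$ is definite on $\kk$. It is graded by $h$, and $s$ reverses this grading, so $\mathfrak r\subset\g^0$. Hence $[\mathfrak r,\h^1]\subset\mathfrak r\cap\g^1=0$.

If $v\in\h^1\cap V_1$, then $\kappa(v,\h^{-1})=2\omega(v,\h^{-1})=0$, so $v\in\mathfrak r\cap\g^1=0$. By dimension, $\h^1$ projects onto $\g_0^1$.

Let $x=x_++x_-\in\mathfrak r$, with $x_\pm\in\g'_{\pm1}$. Both $\kappa(x,\cdot)$ and $\omega(x,\cdot)$ vanish on $\h$, hence so does $\kappa(x_-,\cdot)$. This forces $x_-=0$. Comparing components in $\g^0$ in the equality $[\zeta',x]=x$, we get $x\in V_0$. As $x$ commutes with $\h^1$ and with $V_1$, it commutes with $\g_0^1$. By Lemma~\ref{s:grad}.b, $x=0$.

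Thus $\mathfrak r=0$. The algebra $\h$ is algebraic, being generated by $h$ and by nilpotent elements. The Lie algebra of its unipotent radical lies in $\mathfrak r$. So $\h$ is the Lie algebra of a reductive algebraic subgroup of $\Aut(\g)$.

\emph{Identification of $\Omega$.} By Mostow's theorem \cite{Mo}, a reductive algebraic subgroup of $\Aut(\g)$ is stable under some Cartan involution of $\g$. By conjugacy of maximal compact subgroups, this involution can be chosen trivial on any given compact subgroup of it. Apply this to the group generated by $s$ and the Zariski closure of $H$. We obtain a Cartan involution $\tau'$ which preserves $\h$, commutes with $s$ and is trivial on $\kk$.

The involution $\tau'$ preserves $\g'_0$. The hyperbolic elements of the centre of $\g'_0$ form the line $\R\zeta'$, so $\tau'\zeta'=-\zeta'$.

Let $\mm^\pm$ be the $\pm1$-eigenspaces of $\tau'$ in $\mm$. We have $[\mm^+,\mm^-]\subset\kk\cap\ker(\tau'+1)=0$. Since $\mm^-$ is the whole $(-1)$-eigenspace of $\tau'$ in $\h$, it follows that $\mm^+$ lies in an ideal of $\h$ on which $\tau'=1$. The orthogonal ideal contains the hyperbolic element $h$, hence all the $\h^j$, hence $\h$. So $\mm^+=0$, and by dimension
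\[\mm=\{x-\tau'x\mid x\in\g'_1\}.\]
The Cartan decomposition of $H$ gives $\Omega=\exp(\mm)e$. The Cartan involutions sending $\zeta$ to $-\zeta$ are conjugate under $L$, so some $g\in G$ carries $(o,\zeta,\tau)$ to $(e,\zeta',\tau')$. Then $\Omega=g\mathbb D$. \qed

\medskip
For $X=\Gr_p(\R^n)$, the domain $\mathbb D$ is the set of positive $p$-planes of a form of signature $(p,n-p)$, and its stabilizer in $\mathrm{PGL}(n,\R)$ contains $\mathrm{PO}(p,n-p)$ with finite index. This gives the corollary of \ref{s:main}.

\begin{thebibliography}{Ga2}
\bibitem[Be1]{Be1} Y.~Benoist, Actions propres sur les espaces homog\`enes r\'eductifs, \emph{Ann. of Math.} 144 (1996), 315--347. English translation by I.~Smilga, arXiv:1802.07302.
\bibitem[Be2]{Be2} Y.~Benoist, A survey on divisible convex sets, in \emph{Geometry, analysis and topology of discrete groups}, International Press, 2008.
\bibitem[Bz]{Bz} J.-P.~Benz\'ecri, Sur les vari\'et\'es localement affines et localement projectives, \emph{Bull. Soc. Math. France} 88 (1960).
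\bibitem[Bo]{Bo} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} 2 (1963).
\bibitem[CG]{CG} A.~Chalumeau and B.~Galiay, Proper almost-homogeneous domains of the Einstein universe, preprint, 2024.
\bibitem[Fr]{Fr} S.~Frankel, Complex geometry of convex domains that cover varieties, \emph{Acta Math.} 163 (1989).
\bibitem[Ga1]{Ga1} B.~Galiay, Rigidity of proper almost-homogeneous domains in positive flag manifolds, preprint, 2024.
\bibitem[Ga2]{Ga2} B.~Galiay, Metric properties of domains in real-type Nagano spaces, arXiv:2605.29320.
\bibitem[Ha]{Ha} J.~Hano, On Kaehlerian homogeneous spaces of unimodular Lie groups, \emph{Amer. J. Math.} 79 (1957).
\bibitem[KO]{KO} S.~Kobayashi and T.~Ochiai, Holomorphic structures modeled after compact Hermitian symmetric spaces, in \emph{Manifolds and Lie groups}, Birkh\"auser, 1981.
\bibitem[LZ]{LZ} W.~van Limbeek and A.~Zimmer, Rigidity of convex divisible domains in flag manifolds, \emph{Geom. Topol.} 23 (2019).
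\bibitem[Mo]{Mo} G.~D.~Mostow, Self-adjoint groups, \emph{Ann. of Math.} 62 (1955).
\bibitem[Na]{Na} T.~Nagano, Transformation groups on compact symmetric spaces, \emph{Trans. Amer. Math. Soc.} 118 (1965).
\bibitem[Pr]{Pr} D.~Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987).
\bibitem[St1]{St1} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem[St2]{St2} E.~M.~Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem[Zi]{Zi} A.~Zimmer, Proper quasi-homogeneous domains in flag manifolds and geometric structures, \emph{Ann. Inst. Fourier} 68 (2018).
\end{thebibliography}
\end{document}
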